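\documentclass[10pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumerate}
\usepackage[matrix,arrow]{xy}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\newcommand{\ord}{\text{\rm -ord}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\od}{\mathrm{odd}}
\newcommand{\mF}{{\mathbb F}}
\newcommand{\mS}{{\mathbb S}}
\newcommand{\mZ}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\bHo}{\mathbf{Ho}}
\newcommand{\bSH}{\mathbf{SH}}
\newcommand{\xra}{\xrightarrow}
\newcommand{\tensor}{\otimes}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
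\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{rk}[equation]{Remark}

\begin{document}

\title{Order in topological and exotic triangulated categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $K/n$ be a cone of $n$ times the identity of an object $K$ in a triangulated category. In the derived category of a ring, $K/n$ is annihilated by~$n$. In the stable homotopy category this can fail. Schwede~\cite{Sch} refined this observation to an invariant, the {\em $n$-order} of a triangulated category, which is a positive integer or infinity. He showed that it is infinite for all algebraic triangulated categories. For a prime~$p$ he showed that every {\em topological} triangulated category, i.e., the homotopy category of any stable cofibration category, has $p$-order at least $p-1$, and that this bound is optimal.

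Two questions remain. What is the optimal bound when $n$ is not a prime? And does the bound hold without the hypothesis `topological'? The second question is posed in~\cite{Sch}, following Theorem~8.2. For $n\geq 1$ we set
\[ o(n)\ =\ \min\{\, p-1 \ :\ \text{$p$ is a prime that divides $n$ exactly once}\,\}\ , \]
with $o(n)=\infty$ if there is no such prime. We prove the following:
\begin{itemize}
\item For every $n\geq 1$, every topological triangulated category has $n$-order at least $o(n)$, and the stable homotopy category has $n$-order exactly $o(n)$ (Theorems~\ref{thm-lower} and~\ref{thm-sharp}).
\item The Moore spectrum $\mS/4$ admits the structure of an $E_1$-ring spectrum (Corollary~\ref{cor-four}). Consequently, $\mS/n$ admits such a structure if and only if $o(n)=\infty$ (Corollary~\ref{cor-Moore}).
\item For every prime $p$ there is a triangulated category with an object $X$ such that $p\cdot X/p\neq 0$ (Theorems~\ref{thm-triangulated} and~\ref{thm-exotic}).
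\end{itemize}

The third item answers Schwede's question. It shows that whenever $o(n)$ is finite, some triangulated category has $n$-order~$1$, the smallest possible value. When $o(n)=\infty$ we do not know whether a non-topological triangulated category can have finite $n$-order.

The first two items build on work of Burklund~\cite{Bu}, who constructed $E_1$-structures on $\mS/p^e$ for all prime powers $p^e\neq 4$ with $e\geq 2$. For $n\not\equiv 4$ modulo~8, our bound follows from the theorems of Burklund and Schwede by formal arguments. What is new is the remaining case. The spectrum $\mS/4$ was known to be homotopy associative by Oka~\cite{Ok}, $A_4$ by Bhattacharya~\cite{Bh}, and $A_5$ by Willumsgaard~\cite{Wi}, who records the existence of an $E_1$-structure as an open problem. We deduce it from a general statement, Theorem~\ref{thm-squares}: the quotient of any $E_2$-ring spectrum by the square of any class of even degree is an $E_1$-algebra. The proof uses no obstruction theory. In the universal case, the quotient by $x^2$ is induced from the even part of the endomorphism algebra of the quotient by~$x$; the reason is that the braid groups on $2k$ and $2k+1$ strands have the same homology.

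The paper is organized as follows. Section~\ref{sec-order} recalls the $n$-order and reduces its study to prime powers. Section~\ref{sec-squares} constructs the algebra structures on quotients by squares, and Section~\ref{sec-topological} determines the optimal bound for topological triangulated categories. Section~\ref{sec-lifting} lifts certain diagrams of $\mF_p$-vector spaces to $\mZ/p^2$. These lifts provide the distinguished triangles and octahedra of the exotic triangulated categories constructed in Section~\ref{sec-exotic}. Appendix~\ref{app} records the well-known passage from cofibration categories to stable $\infty$-categories.

\section{Order}\label{sec-order}

Let $\cT$ be a triangulated category and $n\geq 1$. We write $n\cdot K$ for $n$ times the identity of an object~$K$. A {\em cone of $n$ on $K$} is a morphism $\pi:K\to K/n$ that follows $n\cdot K$ in some distinguished triangle. An {\em extension} of $f:K\to X$ is a morphism $\bar f:K/n\to X$ with $\bar f\pi=f$.

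\begin{defn}[{\cite[Def.\,2.1]{Sch}}]
The relation $n\ord(X)\geq k$ is defined by recursion on~$k$. It always holds for $k=0$. For $k\geq 1$ it holds if every morphism with target $X$ has an extension whose cone $C$ satisfies $n\ord(C)\geq k-1$. The {\em $n$-order} of $X$ is the supremum of these~$k$, and $n\ord(\cT)$ is the $n$-order of a zero object.
\end{defn}

We use three elementary properties from~\cite[Sec.\,2]{Sch}.
\begin{itemize}
\item[(O1)] We have $n\ord(X)\geq 1$ if and only if $n\cdot X=0$.
\item[(O2)] We have $n\ord(\cT)=1+\min_K\, n\ord(K/n)$.
\item[(O3)] The $n$-order of a full triangulated subcategory of $\cT$ is at least $n\ord(\cT)$.
\end{itemize}
We denote the stable homotopy category by $\bSH$, and its full subcategories of finite spectra and of finite $p$-local spectra by $\bSH^c$ and $\bSH^c_{(p)}$.

\begin{theorem}[{Schwede~\cite[Thms.\,8.2 and 4.2]{Sch}}]\label{thm-Schwede}
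Let $p$ be a prime.
\begin{enumerate}[\em (i)]
\item Every topological triangulated category $\cT$ satisfies $p\ord(\cT)\geq p-1$.
\item We have $p\ord(\bSH^c_{(p)})\leq p-1$.
\end{enumerate}
\end{theorem}

We call an object {\em $a$-primary} if it is annihilated by a power of~$a$. The object $K/a$ is $a$-primary, because $a\cdot K/a$ factors through~$\pi$ and $a\cdot\pi=0$. Similarly, a cone of a morphism between $a$-primary objects is $a$-primary. If $a$ and $b$ are coprime, then $a$ acts invertibly on $b$-primary objects, so all morphisms between an $a$-primary and a $b$-primary object vanish.

\begin{lemma}\label{lemma-coprime}
Let $a$ and $b$ be coprime.
\begin{enumerate}[\em (i)]
\item If $\pi_a$ and $\pi_b$ are cones of $a$ and $b$ on $K$, then $(\pi_a,\pi_b):K\to K/a\oplus K/b$ is a cone of $ab$ on~$K$.
\item If $X$ is $a$-primary and $Y$ is $b$-primary, then
\[ ab\ord(X\oplus Y)\ =\ \min\{a\ord(X),\ b\ord(Y)\}\ . \]
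\end{enumerate}
\end{lemma}
\begin{proof}
(i) The octahedral axiom provides a distinguished triangle
\[ K/b\ \xra{\ i\ }\ K/ab\ \xra{\ j\ }\ K/a\ \longrightarrow\ \Sigma(K/b) \]
with $j\pi_{ab}=\pi_a$ and $i\pi_b=a\cdot\pi_{ab}$. The third morphism vanishes, so $i$ has a retraction~$r$. Since $a$ is invertible on $K/b$, the morphism $(j,a\cdot r):K/ab\to K/a\oplus K/b$ is an isomorphism. Its composite with $\pi_{ab}$ is $(\pi_a,\pi_b)$.

(ii) We show by induction on $k$ that the left side is at least $k$ if and only if the right side is. This is clear for $k=0$. By~(i), the extensions of a morphism $(f_1,f_2):K\to X\oplus Y$ are precisely the sums $\bar f_1\oplus\bar f_2$ of an extension $\bar f_1:K/a\to X$ of $f_1$ and an extension $\bar f_2:K/b\to Y$ of~$f_2$. A cone of such a sum is the sum of an $a$-primary cone of $\bar f_1$ and a $b$-primary cone of~$\bar f_2$. By induction, it has $ab$-order at least $k-1$ if and only if the two summands have $a$-order and $b$-order at least $k-1$, respectively. As $f_1$ and $f_2$ are arbitrary, the claim follows.
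\end{proof}

Taking $X=Y=0$ and inducting on the number of prime factors, we obtain:

\begin{prop}\label{prop-primary}
For every triangulated category $\cT$ and every $n=\prod_p p^{e_p}$ we have
\[ n\ord(\cT)\ =\ \min_{p\mid n}\ p^{e_p}\ord(\cT)\ . \]
For $n=1$ both sides are infinite.
\end{prop}

\section{Quotients by squares}\label{sec-squares}

In this section we work with $\infty$-categories, and `algebra' means `$E_1$-algebra'. We need three general facts from~\cite{Lu}.
\begin{itemize}
\item The left modules over an $E_2$-algebra $R$ in a presentably symmetric monoidal stable $\infty$-category form a presentably monoidal $\infty$-category with unit~$R$. Morphisms of $E_2$-algebras, and colimit preserving symmetric monoidal functors, induce colimit preserving monoidal functors between these module categories \cite[Secs.\,4.8.5 and 5.1.4]{Lu}.
\item A right adjoint of a (symmetric) monoidal functor is lax (symmetric) monoidal \cite[Cor.\,7.3.2.7]{Lu}. In particular it preserves algebras.
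\item In a presentably monoidal $\infty$-category, let $\Hom(K,C)$ be the object that represents the functor $N\mapsto\Map(N\tensor K,C)$. Then $\End(C)=\Hom(C,C)$ is an algebra, and $C$ is a left module over it \cite[Sec.\,4.7.1]{Lu}.
\end{itemize}

For an $E_2$-ring spectrum $E$ and a class $e\in\pi_dE$, we write $E/e$ for the cofiber of the morphism of left $E$-modules $\Sigma^dE\to E$ determined by~$e$.

\begin{theorem}\label{thm-squares}
Let $E$ be an $E_2$-ring spectrum, $d$ an even integer and $e\in\pi_dE$. Then the projection $E\to E/e^2$ is the unit of an algebra in left $E$-modules, and $E/e$ is a left module over this algebra.
\end{theorem}

Burklund~\cite[Thm.\,1.4]{Bu} obtains an algebra structure on $E/e^2$ when $E$ is an $E_3$-ring spectrum and $E/e$ has a unital multiplication. The latter hypothesis fails for the mod-2 Moore spectrum. We prove the theorem by treating a universal graded example and changing base, a strategy also used in~\cite{HW} and~\cite[Sec.\,4]{Wi}.

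A {\em $\mZ/2$-graded spectrum} is a pair $N=(N^\ev,N^\od)$ of spectra. Day convolution makes these into a presentably symmetric monoidal stable $\infty$-category. The functor that places a spectrum in the even component is symmetric monoidal, and has the right adjoint $N\mapsto N^\ev$. So if $R$ is a $\mZ/2$-graded $E_2$-ring spectrum, then $R^\ev$ is an $E_2$-ring spectrum and $R^\ev\to R$ is a morphism of $E_2$-algebras. We let $\cM$ denote the $\infty$-category of $\mZ/2$-graded left $R$-modules. Extension of scalars is a monoidal functor
\begin{equation}\label{eq-extension}
 R\tensor_{R^\ev}-\ :\ \{\text{left $R^\ev$-modules}\}\ \longrightarrow\ \cM
\end{equation}
with right adjoint $N\mapsto N^\ev$. The underlying spectrum of $N^\ev$ is the mapping spectrum from $R$ to $N$ in~$\cM$.

\begin{prop}\label{prop-root}
Let $R$ be a $\mZ/2$-graded $E_2$-ring spectrum and $x\in\pi_dR^\od$. Suppose that right multiplication by $x$ is an equivalence $\Sigma^dR^\ev\to R^\od$. Then $R\to R/x^2$ is the unit of an algebra in~$\cM$, and $R/x$ is a left module over this algebra.
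\end{prop}
\begin{proof}
Let $L$ be the free $R$-module on a $d$-sphere in the odd component, so that $L^\ev=\Sigma^dR^\od$ and $L^\od=\Sigma^dR^\ev$. The module $C=R/x$ is defined by a cofiber sequence
\[ L\ \xra{\ x\ }\ R\ \longrightarrow\ C \]
in $\cM$. The hypothesis says that $C^\od=0$. The hypothesis also identifies the $R^\ev$-module $L^\ev$ with $\Sigma^{2d}R^\ev$, in such a way that $L^\ev\to R^\ev$ becomes multiplication by~$x^2$. Hence
\[ C^\ev\ \simeq\ R^\ev/x^2 \]
as $R^\ev$-modules under $R^\ev$.

Applying $\Hom(-,C)$ to the cofiber sequence gives a fiber sequence
\[ \End(C)\ \longrightarrow\ C\ \longrightarrow\ \Hom(L,C) \]
in $\cM$, whose first morphism takes the unit of $\End(C)$ to the projection $R\to C$. The even component of $\Hom(L,C)$ is the mapping spectrum from $L$ to~$C$. This spectrum is $\Sigma^{-d}C^\od=0$. So we obtain equivalences
\[ \End(C)^\ev\ \simeq\ C^\ev\ \simeq\ R^\ev/x^2 \]
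of $R^\ev$-modules under $R^\ev$. The left side is an algebra in $R^\ev$-modules, because the right adjoint of~\eqref{eq-extension} is lax monoidal. Therefore
\[ R/x^2\ \simeq\ R\tensor_{R^\ev}\End(C)^\ev \]
is an algebra in $\cM$ with the required unit. The adjunction counit is a morphism of algebras from $R/x^2$ to $\End(C)$, and it makes $C$ a module over $R/x^2$.
\end{proof}

For ordinary commutative rings, this calculation of endomorphisms is familiar from the semiorthogonal decomposition of a square root stack, see~\cite{IU}. The point is that the {\em free} $E_2$-algebra satisfies the hypothesis. This is a reformulation of Arnol'd's repetition theorem~\cite{Ar} for the homology of braid groups; we read it off from Cohen's calculation.

\begin{prop}\label{prop-Arnold}
Let $d$ be even, and let $R$ be the free $\mZ/2$-graded $E_2$-ring spectrum on a class $x\in\pi_dR^\od$. Then right multiplication by $x$ is an equivalence $\Sigma^dR^\ev\to R^\od$.
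\end{prop}
\begin{proof}
Let $\Conf_w$ be the space of unordered configurations of $w$ points in the plane. Let $D_w$ be the Thom spectrum of $d$ times the permutation vector bundle over $\Conf_w$. Then $R^\ev$ is the sum of the $D_w$ for even~$w$, and $R^\od$ is the sum of the $D_w$ for odd~$w$. Multiplication by $x$ is the sum of the maps $\Sigma^dD_w\to D_{w+1}$ induced by adding a point to a configuration.

These are maps of finite spectra, and the bundles are orientable because $d$ is even. By the Thom isomorphism, it suffices to show that adding a point induces an isomorphism
\[ H_*(\Conf_w;\mF_p)\ \longrightarrow\ H_*(\Conf_{w+1};\mF_p) \]
for all even $w$ and all primes~$p$. We call $w$ the weight. Cohen~\cite[Thm.\,3.1]{Co} determined the ring $\bigoplus_w H_*(\Conf_w;\mF_p)$. For $p=2$ it is polynomial on the class of a point and on one generator of weight $2^i$ for each $i\geq 1$. For odd $p$ it is free graded commutative on the class of a point, one generator of weight~$2$, and two generators of weight $2p^i$ for each $i\geq 1$. The class of a point has degree~0 and weight~1, and in both cases all other generators have even weight. So multiplication by the class of a point is bijective from weight $w$ to weight $w+1$ for every even~$w$.
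\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-squares}]
Let $R$ be as in Proposition~\ref{prop-Arnold}. The functor $N\mapsto N^\ev\oplus N^\od$ is symmetric monoidal and preserves colimits, so it takes $R$ to the free $E_2$-ring spectrum on a class of degree~$d$. The class $e$ determines a morphism of $E_2$-ring spectra $R^\ev\oplus R^\od\to E$ that sends $x$ to~$e$. Summing the two components and extending scalars along this morphism is an exact monoidal functor from $\cM$ to left $E$-modules. It takes $R\to R/x^2$ to $E\to E/e^2$, and it takes $R/x$ to $E/e$. We apply it to the algebra and the module provided by Proposition~\ref{prop-root}.
\end{proof}

\begin{cor}\label{cor-four}
For every $m\geq 1$, the Moore spectrum $\mS/m^2$ admits the structure of an $E_1$-ring spectrum, over which $\mS/m$ is a left module. In particular, $\mS/4$ is an $E_1$-ring spectrum.
\end{cor}

\section{The $n$-order in topological triangulated categories}\label{sec-topological}

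We now turn ring structures on Moore spectra into bounds for the order. The unit of any ring structure on $\mS/n$ generates the group $\pi_0(\mS/n)\cong\mZ/n$. Integers prime to $n$ act invertibly on $\mS/n$, so the unit is automatically a cone of $n$ on~$\mS$. The argument for the next proposition is that of~\cite[Props.\,2.5 and 2.6]{Sch}.

\begin{prop}\label{prop-infinite}
Suppose that $\mS/n$ admits the structure of an $E_1$-ring spectrum, and let $\cT$ be a topological triangulated category. Then $n\ord(\cT)=\infty$. If $\mS/m$ is a left module over this ring spectrum, then $X/m$ has infinite $n$-order for every object $X$ of~$\cT$.
\end{prop}
\begin{proof}
We write $A$ for the ring spectrum $\mS/n$. By Proposition~\ref{prop-embedding} we may regard $\cT$ as a full subcategory of the homotopy category of a presentable stable $\infty$-category~$\cD$, in such a way that cones in $\cT$ are cofibers in~$\cD$. Since $\cD$ is tensored over spectra, we can form left $A$-modules in~$\cD$. The forgetful functor from $A$-modules to $\cD$ is exact, and it has the left adjoint $A\tensor-$. The adjunction unit $K\to A\tensor K$ is a cofiber of $n\cdot K$.

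We show by induction on $k$ that every object $Z$ of $\cT$ that underlies an $A$-module satisfies $n\ord(Z)\geq k$. The case $k=0$ is trivial. Given $f:K\to Z$ in~$\cT$, its adjoint is a morphism of $A$-modules $A\tensor K\to Z$. The underlying morphism is an extension $\bar f:K/n\to Z$ of~$f$. A cone of $\bar f$ underlies the cofiber of this morphism of modules, so it has $n$-order at least $k-1$.

The two claims follow by taking $Z=0$ and $Z=X/m\cong\mS/m\tensor X$.
\end{proof}

For the prime powers other than $4$ we quote the following result.

\begin{theorem}[{Burklund~\cite[Thm.\,1.2]{Bu}}]\label{thm-Burklund}
The Moore spectrum $\mS/p^e$ admits the structure of an $E_1$-ring spectrum if $p$ is an odd prime and $e\geq 2$, or if $p=2$ and $e\geq 3$.
\end{theorem}

\begin{theorem}\label{thm-lower}
Let $\cT$ be a topological triangulated category and $n\geq 1$. Then
\[ n\ord(\cT)\ \geq\ o(n)\ . \]
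Equivalently, $n\ord(X/n)\geq o(n)-1$ for every object $X$ of $\cT$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop-primary} we may assume that $n=p^e$ is a prime power. For $e=1$ the claim is Theorem~\ref{thm-Schwede}~(i). For $e\geq 2$ the spectrum $\mS/p^e$ is an $E_1$-ring spectrum, by Corollary~\ref{cor-four} if $p^e=4$ and by Theorem~\ref{thm-Burklund} otherwise. So the order is infinite by Proposition~\ref{prop-infinite}. The reformulation is~(O2).
\end{proof}

\begin{theorem}\label{thm-sharp}
Let $\cT$ be a full triangulated subcategory of $\bSH$ that contains $\bSH^c$. Then $n\ord(\cT)=o(n)$ for every $n\geq 1$.
\end{theorem}
\begin{proof}
The category $\bSH$ is topological, so Theorem~\ref{thm-lower} and~(O3) give
\[ o(n)\ \leq\ n\ord(\bSH)\ \leq\ n\ord(\cT)\ \leq\ n\ord(\bSH^c)\ . \]
By Proposition~\ref{prop-primary} it remains to show that $p\ord(\bSH^c)\leq p-1$ for every prime~$p$.

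A $p$-primary finite spectrum $X$ is $p$-local, so it lies in both $\bSH^c$ and $\bSH^c_{(p)}$. We claim that if $X$ has $p$-order at least $k$ in the first category, then also in the second. We use induction on~$k$. Every finite $p$-local spectrum is the localization $K_{(p)}$ of a finite spectrum~$K$, and every morphism $K_{(p)}\to X$ is the localization of a morphism $f:K\to X$. We choose an extension $\bar f:K/p\to X$ whose cone $C$ has $p$-order at least $k-1$ in $\bSH^c$. The localization of $\bar f$ is an extension of the given morphism. Its cone is again $C$, because $C$ is $p$-primary. The inductive hypothesis for $C$ proves the claim.

For $X=0$ the claim says that $p\ord(\bSH^c)\leq p\ord(\bSH^c_{(p)})$, and Theorem~\ref{thm-Schwede}~(ii) finishes the proof.
\end{proof}

\begin{cor}\label{cor-Moore}
The Moore spectrum $\mS/n$ admits the structure of an $E_1$-ring spectrum if and only if no prime divides $n$ exactly once.
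\end{cor}
\begin{proof}
If $\mS/n$ is an $E_1$-ring spectrum, then $o(n)=n\ord(\bSH)=\infty$ by Theorem~\ref{thm-sharp} and Proposition~\ref{prop-infinite}. Conversely, $\mS/n$ is the product of the spectra $\mS/p^{e_p}$ by Lemma~\ref{lemma-coprime}~(i). If $e_p\geq 2$ for all $p\mid n$, then each factor is an $E_1$-ring spectrum by Corollary~\ref{cor-four} and Theorem~\ref{thm-Burklund}.
\end{proof}

\begin{rk}
By Corollary~\ref{cor-four} and Proposition~\ref{prop-infinite}, every object of the form $X/m$ in a topological triangulated category has infinite $m^2$-order. For example, the mod-2 Moore spectrum has $2$-order zero, but infinite $4$-order.
\end{rk}

\section{Lifting diagrams of vector spaces}\label{sec-lifting}

We fix a prime $p$. All vector spaces are over $\mF_p$, and all diagrams of vector spaces have finite total dimension. A {\em lift} of a vector space $V$ is a free $\mZ/p^2$-module $\tilde V$ with an isomorphism $\tilde V/p\cong V$. Lifts of linear maps and of diagrams are defined accordingly.

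A {\em sequence} is a diagram $\cdots\to V_i\to V_{i+1}\to\cdots$ indexed by consecutive integers. The {\em interval sequence} $[a,b]$ consists of a copy of the ground ring in each of the positions $a,\dots,b$, connected by identity maps, and of zeros elsewhere. A sequence of $\mZ/p^2$-modules is {\em split} if it is isomorphic to a finite sum of interval sequences. A split sequence remains split if we restrict it to a smaller set of consecutive indices, or change the signs of some of its maps. The kernel and cokernel of any map in a split sequence are free, and their formation commutes with reduction modulo~$p$.

\begin{lemma}\label{lemma-sequences}
\begin{enumerate}[\em (i)]
\item Every sequence of vector spaces has a split lift, and the lifts of the individual terms may be prescribed.
\item Every morphism between the reductions of two split sequences lifts to a morphism of the split sequences. In particular, any two split lifts of a sequence are isomorphic by an isomorphism that reduces to the identity.
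\end{enumerate}
\end{lemma}
\begin{proof}
(i) Every sequence of vector spaces is a sum of interval sequences, by the classification of representations of quivers of type~$A$. This gives a split lift. Any two lifts of a single vector space are isomorphic over the identity, so we may prescribe the terms.

(ii) It suffices to treat two interval sequences $[a,b]$ and $[c,d]$. Over either ground ring, the morphisms from the first to the second vanish unless $c\leq a\leq d\leq b$. In that case they are the multiples of the morphism that is the identity in the positions $a,\dots,d$. So reduction is surjective on morphisms. Finally, a lift of an isomorphism of vector spaces is an isomorphism.
\end{proof}

\begin{defn}
An {\em octahedral diagram} consists of modules $M_i$, $P_i$, $Q_i$ for $i\in\mZ$ and linear maps
\[ M_i\ \xra{\ \alpha_i\ }\ P_i\ \xra{\ \alpha'_i\ }\ M_{i+1}\ ,\qquad
   M_i\ \xra{\ \beta_i\ }\ Q_i\ \xra{\ \beta'_i\ }\ M_{i+1} \]
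that satisfy $\alpha'_i\alpha_i=\beta'_i\beta_i$, $\ \alpha_{i+1}\alpha'_i=0$ and $\beta_{i+1}\beta'_i=0$ for all~$i$.
\end{defn}

\begin{lemma}\label{lemma-octahedral}
Every octahedral diagram of vector spaces lifts to an octahedral diagram of $\mZ/p^2$-modules in which every sequence formed from composites of the structure maps is split.
\end{lemma}
\begin{proof}
We call a linear map between modules with chosen bases a {\em partial injection} if it sends each basis vector to a basis vector or to zero, and no two basis vectors to the same basis vector. It suffices to find bases for which all structure maps are partial injections. Indeed, the free $\mZ/p^2$-modules on these bases then form a lift, since the relations can be checked on basis vectors. Composites of partial injections are partial injections, and every sequence of partial injections is split.

We argue by induction on the total dimension. Suppose first that $d_i=\alpha'_i\alpha_i=\beta'_i\beta_i$ is nonzero for some~$i$. We choose $m\in M_i$ and a linear form $\lambda$ on $M_{i+1}$ with $\lambda(d_im)=1$. Since $\alpha_{i+1}d_i=0$ and $\beta_{i+1}d_i=0$, the four vectors $m$, $\alpha_im$, $\beta_im$ and $d_im$ span a subdiagram, and they form bases of the required kind for it. The subspaces
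\[ \ker(\lambda d_i)\subset M_i\ ,\quad \ker(\lambda\alpha'_i)\subset P_i\ ,\quad
   \ker(\lambda\beta'_i)\subset Q_i\ ,\quad \ker(\lambda)\subset M_{i+1}\ , \]
together with all the other spaces, form a complementary subdiagram, because $d_i\alpha'_{i-1}=0$ and $d_i\beta'_{i-1}=0$. The inductive hypothesis applies to this complement.

Now suppose that all $d_i$ vanish. The space $M_i$ contains the two flags
\[ \im(\alpha'_{i-1})\subseteq\ker(\alpha_i)\qquad\text{and}\qquad\im(\beta'_{i-1})\subseteq\ker(\beta_i)\ . \]
Any two flags in a vector space have a common adapted basis. So we can choose a basis of $M_i$ such that each of these four subspaces is spanned by basis vectors. The nonzero images of the basis vectors under $\alpha_i$ are linearly independent, and they lie in $\ker(\alpha'_i)$ because $d_i=0$. We extend them to a basis of $\ker(\alpha'_i)$. Then we add one preimage under $\alpha'_i$ of each basis vector of $M_{i+1}$ that lies in $\im(\alpha'_i)$. The result is a basis of $P_i$ for which $\alpha_i$ and $\alpha'_i$ are partial injections. We choose a basis of $Q_i$ in the same way.
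\end{proof}

\section{Exotic triangulated categories}\label{sec-exotic}

In this section we construct a triangulated category $\cE_p$ with an object $X$ such that $p\cdot X/p\neq 0$. We start from the bounded homotopy category of free $\mZ/p^2$-modules and change the way morphisms are added, using the extension $\mZ/p^2\to\mF_p$.

The model for this is the exotic triangulated category of free $\mZ/4$-modules of Muro, Schwede and Strickland~\cite{MSS}, whose construction is specific to the prime~2. Rizzardo and Van den Bergh~\cite{RV} found a non-topological triangulated category that is linear over a field, and hence has infinite $n$-order for all~$n$. Other exotic structures have appeared recently in~\cite{DM,HL,Zh}; to our knowledge, Schwede's question has remained open. The endomorphisms by which we alter multiplication by $p$ are of the kind that occur in the calculations of centers of triangulated categories by Linckelmann~\cite{Li} and by Krause and Ye~\cite{KY}.

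We let $\cK$ be the homotopy category of those bounded complexes of finitely generated free $\mZ/p^2$-modules whose differential is divisible by~$p$. Every bounded complex of finitely generated free $\mZ/p^2$-modules is homotopy equivalent to one of these. So $\cK$ is a triangulated category, and its shift functor $\Sigma$ is an automorphism.

If $Y$ and $Y'$ are free $\mZ/p^2$-modules with reductions $\bar Y$ and $\bar Y'$, and $g:\bar Y\to\bar Y'$ is linear, then we write $pg:Y\to Y'$ for $p$ times any lift of~$g$. The assignment $g\mapsto pg$ is a bijection onto the set of homomorphisms that vanish modulo~$p$. In particular, the differential of an object $Y$ of $\cK$ has the form $p\delta$ for a unique linear map $\delta:\bar Y\to\bar Y$ of degree~$-1$. We define a graded vector space by
\[ B(Y)\ =\ \im(\delta)\ \subseteq\ \bar Y\ . \]
The reduction of a chain map commutes with $\delta$, and homotopic chain maps have the same reduction. So $B$ is an additive functor on~$\cK$, and $B_j(\Sigma Y)=B_{j-1}(Y)$.

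\begin{construction}
Let $g:B(Y)\to B(Y')$ be a linear map of degree~0. We choose an extension $\hat g:\bar Y\to B(Y')\subseteq\bar Y'$ of degree~0. Then $p\hat g:Y\to Y'$ is a chain map, because its composites with both differentials vanish. We denote its homotopy class by
\[ \iota(g)\ :\ Y\ \longrightarrow\ Y'\ . \]
This class is independent of the extension. Indeed, the difference of two extensions vanishes on $\im(\delta)$ and takes values in $\im(\delta')$. So it can be written as $\delta'h$ for a linear map $h$ of degree~1 with $h\delta=0$. Any lift of $h$ is a null-homotopy of $p(\delta'h+h\delta)=p\delta'h$.

The assignment $\iota$ is additive and commutes with the shift. For all composable morphisms $f$ and $f'$ of $\cK$ it satisfies
\begin{equation}\label{eq-iota}
 B(\iota(g))=0\qquad\text{and}\qquad f'\circ\iota(g)\circ f\ =\ \iota\big(B(f')\circ g\circ B(f)\big)\ .
\end{equation}
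The first relation holds because $p\hat g$ reduces to zero. The second holds because $\bar f'\hat g\bar f$ is an admissible extension of $B(f')gB(f)$.
\end{construction}

\begin{construction}
We define an auxiliary additive category $\tilde\cK$. An object is an object $Y$ of $\cK$ together with a graded lift $\tilde B(Y)$ of $B(Y)$. A morphism is a pair $(f,\tilde f)$ of a morphism $f:Y\to Y'$ in $\cK$ and a graded lift $\tilde f:\tilde B(Y)\to\tilde B(Y')$ of~$B(f)$. Addition, composition and the shift are defined componentwise. By~\eqref{eq-iota}, the pairs
\[ (\iota(g),\,-pg)\ ,\qquad\text{for linear maps } g:B(Y)\to B(Y')\text{ of degree }0\ , \]
are morphisms of $\tilde\cK$ and form an ideal $J$, which is invariant under the shift and its inverse. We define
\[ \cE_p\ =\ \tilde\cK/J\ . \]
This is an additive category with a shift automorphism, and the functor $B$ descends to it.
\end{construction}

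Two lifts of a linear map differ by $pg$ for a unique~$g$. This gives the property of $\cE_p$ that we use throughout:
\begin{itemize}
\item[($*$)] For every morphism $u$ of $\cE_p$ and every lift $\tilde u$ of $B(u)$, there is exactly one morphism $f$ of $\cK$ such that $(f,\tilde u)$ represents~$u$.
\end{itemize}

A triangle $X\to Y\to Z\to\Sigma X$ in $\tilde\cK$ has an associated {\em long sequence}
\[ \cdots\ \longrightarrow\ \tilde B_j(X)\ \longrightarrow\ \tilde B_j(Y)\ \longrightarrow\ \tilde B_j(Z)
 \ \longrightarrow\ \tilde B_{j-1}(X)\ \longrightarrow\ \cdots\ . \]
We call the triangle {\em good} if its underlying triangle in $\cK$ is distinguished and its long sequence is split. The long sequence is not required to be exact. A triangle in $\cE_p$ is {\em distinguished} if it is isomorphic to the image of a good triangle.

\begin{theorem}\label{thm-triangulated}
The shift and the distinguished triangles make $\cE_p$ into a triangulated category.
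\end{theorem}
\begin{proof}
We verify the axioms in the form (T1)--(T4) of~\cite[App.\,A]{Sch}. In this form, (T4) asks for the existence of an octahedron on every pair of composable morphisms, and so it includes the existence of cones.

{\bf (T1)} The triangle $0\to Y\xra{\Id}Y\to 0$ is good.

{\bf (T2 -- Rotation)} Rotating a triangle in either direction changes its long sequence only by reindexing and by signs. So the rotations of a good triangle are good.

{\bf (T3 -- Completion of triangles)} It suffices to consider two good triangles. We denote their morphisms by $(f,\tilde f),(g,\tilde g),(h,\tilde h)$ and by $(f',\tilde f'),(g',\tilde g'),(h',\tilde h')$. Let $a$ and $b$ be morphisms in $\cE_p$ between their first and second objects, respectively, that form a commutative square with the two first morphisms.

By Lemma~\ref{lemma-sequences}~(ii), applied in each degree, there are lifts $\tilde a_0$ of $B(a)$ and $\tilde b_0$ of $B(b)$ with $\tilde b_0\tilde f=\tilde f'\tilde a_0$. We represent $a$ and $b$ by pairs $(a_0,\tilde a_0)$ and $(b_0,\tilde b_0)$. The uniqueness in~($*$) shows that $b_0f=f'a_0$ in~$\cK$. So there is a morphism of triangles $(a_0,b_0,c_0)$ in~$\cK$.

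The maps $B(a)$, $B(b)$ and $B(c_0)$ form a morphism between the reductions of the two long sequences. By Lemma~\ref{lemma-sequences}~(ii) it lifts to a morphism $(\tilde a,\tilde b,\tilde c_0)$ of the long sequences. We now represent $a$ and $b$ by new pairs $(a_1,\tilde a)$ and $(b_1,\tilde b)$. As before, $b_1f=f'a_1$, so there is a morphism of triangles $(a_1,b_1,c_1)$ in~$\cK$.

Since $B(a_1)=B(a_0)$ and $B(b_1)=B(b_0)$, the difference $e=B(c_1)-B(c_0)$ satisfies $eB(g)=0$ and $B(h')e=0$. So $e$ factors through a map $\coker B(g)\to\ker B(h')$. The long sequences are split, so this map lifts to a map $\coker\tilde g\to\ker\tilde h'$. Hence $e$ has a lift $\tilde e$ with $\tilde e\tilde g=0$ and $\tilde h'\tilde e=0$. Then $(a_1,\tilde a)$, $(b_1,\tilde b)$ and $(c_1,\tilde c_0+\tilde e)$ form a morphism of triangles in~$\tilde\cK$. Its image in $\cE_p$ completes $a$ and~$b$.

{\bf (T4 -- Octahedral axiom)} Let $u:X\to Y$ and $v:Y\to Z$ be morphisms in~$\cE_p$. By Lemma~\ref{lemma-sequences}~(i) there are lifts $\tilde u$ of $B(u)$ and $\tilde v$ of $B(v)$ such that
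\begin{equation}\label{eq-given}
 \tilde B_j(X)\ \xra{\ \tilde u\ }\ \tilde B_j(Y)\ \xra{\ \tilde v\ }\ \tilde B_j(Z)
\end{equation}
is split for every~$j$. We represent $u$ and $v$ by pairs $(f,\tilde u)$ and $(f',\tilde v)$. The octahedral axiom in $\cK$ provides distinguished triangles
\begin{align*}
 &X\xra{\ f\ }Y\xra{\ g\ }U\xra{\ h\ }\Sigma X\ , &
 &Y\xra{\ f'\ }Z\xra{\ g'\ }W\xra{\ h'\ }\Sigma Y\ ,\\
 &X\xra{\ f'f\ }Z\xra{\ g''\ }V\xra{\ h''\ }\Sigma X\ , &
 &U\xra{\ x\ }V\xra{\ y\ }W\xra{\ (\Sigma g)h'\ }\Sigma U
\end{align*}
that satisfy
\begin{equation}\label{eq-relations}
 xg=g''f'\ ,\qquad h'y=(\Sigma f)h''\ ,\qquad h=h''x\ ,\qquad g'=yg''\ .
\end{equation}
We arrange these objects and all their shifts in a diagram that is infinite in both directions, and on which $\Sigma$ acts as a glide reflection:
\[ \xymatrix@R=5mm@C=7mm{
 & & U\ar[dr]^x & & W\ar[dr]^{h'} & & \Sigma Z\ar[dr]^{\Sigma g''} & & \\
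 \cdots & Y\ar[ur]^g\ar[dr]_{f'} & & V\ar[ur]^y\ar[dr]_{h''} & &
 \Sigma Y\ar[ur]^{\Sigma f'}\ar[dr]_{\Sigma g} & & \Sigma V & \cdots\\
 & & Z\ar[ur]_{g''} & & \Sigma X\ar[ur]_{\Sigma f} & & \Sigma U\ar[ur]_{\Sigma x} & & } \]
The squares commute by~\eqref{eq-relations}. Every composite of two arrows that leaves an outer row and returns to the same row is a shift of $yx$, $(\Sigma f')h'$, $h''g''$ or $gf$, and hence zero. So applying $B_0$ gives an octahedral diagram of vector spaces. Each homogeneous component of $B(X)$, $B(Y)$, $B(Z)$, $B(U)$, $B(V)$ and $B(W)$ occurs in it exactly once.

We lift this diagram by Lemma~\ref{lemma-octahedral}. For each $j$, the lifted diagram contains a split lift of $B_j(X)\to B_j(Y)\to B_j(Z)$. By Lemma~\ref{lemma-sequences}~(ii), this lift is isomorphic to~\eqref{eq-given} over the identity. After transporting the lifted diagram along these isomorphisms, we may assume that it contains the sequences~\eqref{eq-given}.

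The lifted diagram now makes $U$, $V$ and $W$ into objects of $\tilde\cK$. It makes $g$, $g''$, $h'$, $h''$, $x$ and $y$ into morphisms of~$\tilde\cK$. We lift $h$ and $g'$ by means of the last two relations in~\eqref{eq-relations}. Then all four relations hold in~$\tilde\cK$. The long sequences of the four triangles consist of composites of structure maps of the lifted diagram, so they are split, and the triangles are good. Their images in $\cE_p$ form an octahedron on $u$ and~$v$.
\end{proof}

\begin{theorem}\label{thm-exotic}
For every prime $p$, the triangulated category $\cE_p$ has an object $X$ with $p\cdot X/p\neq 0$. Hence $\cE_p$ has $n$-order exactly~$1$ for every $n$ that is divisible by $p$ exactly once. For odd $p$, the category $\cE_p$ is not topological.
\end{theorem}
\begin{proof}
Let $X$ be the complex consisting of $\mZ/p^2$ in degree~0. Let $C$ be the complex $\mZ/p^2\xra{\,p\,}\mZ/p^2$ in degrees 1 and~0. Then $B(X)=0$, and $B(C)$ is a copy of $\mF_p$ in degree~0, which we lift to~$\mZ/p^2$. The mapping cone triangle
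\[ X\ \xra{\ p\cdot X\ }\ X\ \longrightarrow\ C\ \longrightarrow\ \Sigma X \]
in $\cK$, equipped with the zero maps as lifts, is a good triangle. Its first morphism is $p$ times the identity of $X$ in~$\tilde\cK$. So $C$ is an object $X/p$ in~$\cE_p$.

The null-homotopic chain endomorphisms of $C$ are those that multiply by the same multiple of $p$ in both degrees. So $p\cdot C=0$ in~$\cK$. On the other hand, $\iota(\Id_{B(C)})$ multiplies by $p$ in degree~0 and by zero in degree~1, so it is nonzero in~$\cK$. In $\cE_p$, the morphism $p\cdot C$ is represented by the pair $(0,p\cdot\Id)$, and hence also by $(\iota(\Id_{B(C)}),0)$. By~($*$) it is nonzero.

Properties (O1) and (O2) now show that $p\ord(\cE_p)=1$. The statement about the $n$-order follows from Proposition~\ref{prop-primary}. For odd $p$ we have $1<p-1$, so $\cE_p$ is not topological by Theorem~\ref{thm-Schwede}~(i).
\end{proof}

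\begin{rk}
The category $\cE_p$ is $\mZ/p^2$-linear, so its $p^e$-order is infinite for all $e\geq 2$. By Proposition~\ref{prop-primary}, the one question left open about lower bounds for the order is whether some triangulated category has finite $p^e$-order for a prime $p$ and an exponent $e\geq 2$. By Theorem~\ref{thm-lower}, such a category cannot be topological.
\end{rk}

\appendix

\section{Cofibration categories and stable $\infty$-categories}\label{app}

The following comparison was used in Proposition~\ref{prop-infinite}. It is well known, and we include the deduction from the literature for completeness. We work in a universe in which the given cofibration category is small.

\begin{prop}\label{prop-embedding}
Let $\cC$ be a stable cofibration category. Then there is a fully faithful additive functor from $\bHo(\cC)$ to the homotopy category of a presentable stable $\infty$-category that takes the first two morphisms of every distinguished triangle to a cofiber sequence.
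\end{prop}
\begin{proof}
Let $L\cC$ be the $\infty$-categorical localization of $\cC$ at the weak equivalences. Its homotopy category is $\bHo(\cC)$. By the dual of~\cite[Prop.\,7.5.6]{Ci}, $L\cC$ has finite colimits, and the functor $\cC\to L\cC$ preserves initial objects and pushouts along cofibrations. It also preserves terminal objects, because the adjunction between $\cC$ and the one-point category descends to the localization. So $L\cC$ is pointed, and $A\to B\to B/A$ is a cofiber sequence in $L\cC$ for every cofibration $A\to B$. In particular, the suspension of $L\cC$ induces the suspension functor of $\bHo(\cC)$, which is an equivalence by hypothesis.

Every object of $L\cC$ is therefore a suspension, and so the map $\Map(X,Y)\to\Map(\Sigma X,\Sigma Y)$ is a loop map. On the $j$-th homotopy group it induces the bijection $[\Sigma^jX,Y]\to[\Sigma^{j+1}X,\Sigma Y]$, for all $j\geq 0$. Hence suspension is an equivalence of $L\cC$, and $L\cC$ is stable by~\cite[Cor.\,1.4.2.27]{Lu}. The Ind-completion of $L\cC$ is presentable and stable, and the embedding of $L\cC$ into it is fully faithful and exact. It induces the required functor.
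\end{proof}

\end{document}
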